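\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{On the quasi-isometric rigidity of twin building lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that twin building lattices are quasi-isometrically rigid, whatever their Weyl group: every quasi-isometry of such a lattice is at bounded distance from an isomorphism between subgroups of finite index, and every finitely generated group quasi-isometric to it is virtually isomorphic to it. It follows that a simple Kac--Moody lattice is the only finitely generated simple group in its quasi-isometry class. An appendix establishes a splitting criterion for flats in products of CAT(0) spaces.
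\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quasi-isometric rigidity}
Let $\Gamma$ be a finitely generated group. Its quasi-isometries, taken up to bounded distance, form a group $\QI(\Gamma)$. The isomorphisms between its finite index subgroups, two of them being identified when they agree on a finite index subgroup, form the \textbf{abstract commensurator} $\Comm(\Gamma)$. There is a natural homomorphism $\Comm(\Gamma)\to\QI(\Gamma)$. The rigidity problem asks whether it is an isomorphism, and which groups are quasi-isometric to $\Gamma$.

For non-uniform lattices in semi-simple Lie groups, this problem was solved by R.~Schwartz, B.~Farb and A.~Eskin \cite{Sch1,Sch2,FS,Esk}. The $S$-arithmetic case in characteristic~$0$ is due to J.~Taback \cite{Tab} and K.~Wortman \cite{Wor1,Wor2}. Wortman also treated arithmetic lattices with higher-rank factors in positive characteristic, by means of an orbit closure theorem of M.~Einsiedler and A.~Mohammadi \cite[Appendix]{EM}.

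We consider the following groups. Let $(X_+,X_-)$ be a thick, locally finite twin building of type $(W,S)$, with $S$ finite and $W$ infinite, and let $\OO\subset X_+\times X_-$ be the set of pairs of opposite chambers. A \textbf{twin building lattice} is a group $\Gamma$ of type-preserving automorphisms of the twin building which is transitive on $\OO$ and is a lattice in $G_+\times G_-$, where $G_\pm$ is the closure of its image in $\Aut(X_\pm)$. \emph{We always assume that $W$ has no finite irreducible factor}; discarding such factors only divides $\Gamma$ by a finite normal subgroup. The main examples are the Kac--Moody groups over $\FF_q$, modulo their centres, for instance when $q\geqslant|S|$ \cite{Rem1,CG}.

P.-E.~Caprace and B.~R\'emy \cite{CR} proved that twin building lattices are undistorted, and pointed to their quasi-isometric rigidity as an open problem. We solve it for all Weyl groups.

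\begin{thm}\label{thm:main}
Let $\Gamma$ be a twin building lattice.
\begin{enumerate}
\item The natural map $\Comm(\Gamma)\to\QI(\Gamma)$ is an isomorphism.
\item Let $\Lambda$ be any finitely generated group. Every quasi-isometry $\Lambda\to\Gamma$ is, on a subgroup of finite index, at bounded distance from a homomorphism whose kernel is finite and whose image has finite index.
\end{enumerate}
In particular, two twin building lattices are quasi-isometric if and only if they have isomorphic subgroups of finite index.
\end{thm}

The arithmetic results quoted above meet this statement only in affine type. In the other types $\Gamma$ is typically non-linear, so that homogeneous dynamics is not available. Nor can one rely on the rigidity of the buildings. This is known for higher-rank Euclidean buildings \cite{KL} and for Fuchsian buildings admitting uniform lattices \cite{BP,Xie}, but it fails for instance when $W$ is virtually free. Our proof makes no assumption of rigidity or hyperbolicity on $X_\pm$, and it does not use root groups.

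\subsection{Simple groups}
Take a split Kac--Moody group over $\FF_q$ whose Weyl group is irreducible, infinite and not affine, with $q\geqslant\max\{4,|S|\}$. Its derived group modulo the centre is a simple twin building lattice \cite{CRsimple}. It is finitely presented if any two elements of $S$ generate a finite group \cite{AM}. In \cite{CR}, an estimate of the quasi-flat rank shows that these simple groups lie in infinitely many quasi-isometry classes. Theorem~\ref{thm:main} gives the full classification.

\begin{cor}\label{cor:simple}
Let $\Gamma$ be a simple twin building lattice. Then $\QI(\Gamma)=\Aut(\Gamma)$, and every finitely generated simple group quasi-isometric to $\Gamma$ is isomorphic to $\Gamma$.
\end{cor}

For split Kac--Moody groups with $q\geqslant4$, the isomorphism problem was solved by Caprace and B.~M\"uhlherr \cite{CM}: isomorphisms come from isomorphisms of twin root data. The word metric thus remembers more than the buildings, which non-isomorphic Kac--Moody groups may share \cite{Rem2}.

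By way of comparison, the simple groups of M.~Burger and Sh.~Mozes \cite{BM} are all quasi-isometric to one another. Some simple groups of Thompson type are distinguished by their finiteness properties \cite{SWZ}. The simple uniform lattices on $\widetilde C_2$-buildings found by Th.~Titz Mite and S.~Witzel \cite{TW} inherit rigidity from their buildings.

\subsection{Extension of quasi-isometries to the buildings}
Write $X=X_+\times X_-=X_1\times\dots\times X_m$, where each $X_i$ is an irreducible building; thus $m=2$ when $W$ is irreducible. Non-distortion says that the orbit map $\Gamma\to\OO$ is a quasi-isometry for the metric induced from $X$. The first half of our proof is the following statement.

\begin{thm}\label{thm:split}
For each $L$ there is $L'$ with the following property. For any $L$-quasi-isometry $f$ of $\OO$, there are a permutation $\pi$ of $\{1,\dots,m\}$ and $L'$-quasi-isometries $\varphi_i\colon X_i\to X_{\pi(i)}$ such that $d\big(f(p)_{\pi(i)},\varphi_i(p_i)\big)\leqslant L'$ for all $p\in\OO$ and all $i$.
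\end{thm}

For maps defined on a whole product, results of this kind are due to M.~Kapovich, B.~Kleiner and B.~Leeb \cite{KKL}. We borrow from them the strategy of passing through asymptotic cones and excluding maps of bounded displacement, and from \cite{KL} the use of the local homology of top-dimensional flats. Our difficulty is that $\OO$ is only a subset of $X$, and misses arbitrarily large balls. The idea that a generic flat stays sublinearly close to a lattice goes back to Eskin \cite{Esk}; see also \cite{LYZ} for random subsets of products of trees. We apply it to flats together with their branchings along walls.

The second half of the proof replaces the arithmetic arguments of the classical case by a propagation principle. Suppose that a product map almost preserves $\OO$. If it is close to the identity on a large ball of $X_-$, then it remains so along all galleries of chambers opposite the centre of that ball. These galleries reach far enough in $X_+$ to control the whole of $X_-$ in return. By compactness, it follows that there are only finitely many $L$-quasi-isometries up to translation and bounded distance, and this forces each of them to commensurate $\Gamma$.

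\medskip
Section~\ref{sec:prel} collects what we need on twinnings. Section~\ref{sec:split} proves Theorem~\ref{thm:split}, and Section~\ref{sec:rigid} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:simple}. Appendix~\ref{sec:app} does not involve buildings and contains the topological results used in Section~\ref{sec:split}.

\section{Opposite chambers and generic position}\label{sec:prel}

Our reference for buildings is \cite{AB}. A building is identified with its set of chambers, with gallery distance $d$ and Weyl distance $\delta$. Balls are closed. An \textbf{$L$-quasi-isometry} has multiplicative and additive constants $L$, and $L$-dense image. We fix $o=(o_+,o_-)\in\OO$.

Since $\Gamma$ is transitive on $\OO$, it acts strongly transitively, hence Weyl-transitively, on each $X_i$ \cite[Chapter~6]{AB}. The lattice condition means that the stabilizers $\Gamma_p$ of the chambers $p\in X$ are finite and that
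\begin{equation}\label{eq:covol}
\sum_{p\in\Gamma\backslash X}\frac1{|\Gamma_p|}<\infty .
\end{equation}
The gallery-lifting argument of \cite[\S\S2--3]{CR} shows, in any twin building, that two points $p,q\in\OO$ are joined inside $\OO$ by at most $2d(p,q)$ steps of length at most $2$. Hence $\Gamma$ is finitely generated and the orbit map $\Gamma\to\OO$ is a quasi-isometry, whether or not $\Gamma$ has root groups.

The \textbf{height} $h(x,y)$ of $(x,y)\in X_+\times X_-$ is the length of the codistance $\delta^*(x,y)$. When one of the two chambers runs through a panel, $h$ takes two consecutive values, the larger one exactly once. If $h(x,y)>0$, it can be lowered by moving either chamber to an adjacent one. Thus $h$ is the distance to $\OO$.

\begin{lem}\label{lem:twin}
The following hold, as well as the statements obtained by exchanging signs.
\begin{enumerate}
\item Let $(x,y)\in\OO$ and $y'\in X_-$. There is a gallery of length $h(x,y')$ which starts at $x$, consists of chambers opposite $y$, and ends at a chamber opposite $y'$.
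\item For $y,y'\in X_-$ there is a chamber $x$ opposite $y$ with $h(x,y')=d(y,y')$.
\item For $p\in\OO$ and $x\in X_i$ there is $q\in\OO$ with $q_i=x$ and $d(p,q)\leqslant2d(p_i,x)$.
\item Any $p,q\in\OO$ are joined in $\OO\cap B(p,2d(p,q))$ by a chain of $3m/2$ steps, each of which changes at most one of the $m$ coordinates.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $h(x,y')>0$, choose a panel of $x$ whose other chambers all have smaller height with respect to $y'$. By thickness there are at least two of them, and only one fails to be opposite $y$. Move to one which is opposite $y$, and repeat.

(ii) Take the chamber opposite $y$ in a twin apartment containing $y$ and $y'$.

(iii) Replacing $p_i$ by $x$ gives a point of height at most $d(p_i,x)$. Lower the height to $0$ by moving in the half which does not have $X_i$ as a factor.

(iv) Suppose that $W$ is irreducible, and let $p=(x,y)$ and $q=(x',y')$. By (i) there is $x''$ opposite both $y$ and $y'$ with $d(x,x'')\leqslant d(y,y')$. Use the chain $p,(x'',y),(x'',y'),q$. In general the twin building is a product of irreducible ones, $\OO$ is the product of their sets of opposite pairs, and we treat these one after the other.
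\end{proof}

The next lemma is the only place where \eqref{eq:covol} is used. Its constant $t(N)$ does not depend on the diameters of the sets involved.

\begin{lem}\label{lem:generic}
For each $N$ there is $t(N)$ with the following property. Let $Q\subset\OO$ have at most $N$ elements and, for each $i$ and each $x\in X_i$, let $T_x\subset X_i$ have at most $N$ elements. Then there are automorphisms $k_x$ of $X_i$ fixing $x$ such that, for every $p\in Q$,
$$h\leqslant t(N)\quad\text{on}\quad k_{p_1}T_{p_1}\times\dots\times k_{p_m}T_{p_m}.$$
\end{lem}

\begin{proof}
Choose the $k_x$ independently, according to Haar measure, in the compact groups of type-preserving automorphisms fixing $x$. Let $p\in Q$ and $u\in\prod_iT_{p_i}$, and set $w=\delta(p,u)$. By Weyl-transitivity, the chamber $u'=(k_{p_i}u_i)_i$ is uniformly distributed among the chambers at Weyl distance $w$ from $p$. Their number $n_w$ does not depend on $p$, and $n_w=n_{w^{-1}}$.

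Let $q\in X$. If $\delta(p,\gamma q)=w$ then $\delta(q,\gamma^{-1}p)=w^{-1}$, so this happens for at most $n_w|\Gamma_p|$ elements $\gamma\in\Gamma$. Hence $u'$ lies in $\Gamma q$ with probability at most $|\Gamma_p|/|\Gamma_q|=|\Gamma_o|/|\Gamma_q|$. By \eqref{eq:covol}, there is $t$ depending only on $N$ such that $h(u')>t$ has probability less than $N^{-m-1}$. There are at most $N^{m+1}$ pairs $(p,u)$, so some choice of the $k_x$ suits all of them.
\end{proof}

\section{Splitting of quasi-isometries}\label{sec:split}

In this section we prove Theorem~\ref{thm:split}, first for asymptotic cones and then for $\OO$ itself.

\subsection{Branching flats}
We view the chambers of $X_i$ as points of its Davis realization. This is a proper CAT(0) space, whose metric $d_0$ is bi-Lipschitz equivalent to $d$ on chambers. Let $W_i$ be the Weyl group of $X_i$, let $\Sigma_i$ be its Davis complex, and let $r_i\geqslant1$ be the maximal rank of a free Abelian subgroup of $W_i$. Set $r=\sum_ir_i$.

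Fix a non-principal ultrafilter $\omega$. Given base points in $\OO$ and scales $\lambda_n\to\infty$, we obtain asymptotic cones $C_i$ of the spaces $(X_i,d_0)$; they are complete CAT(0) spaces. The corresponding cone of $\OO$ is the set $Z\subset\prod_iC_i$ of limits of sequences of height $o(\lambda_n)$. By Lemma~\ref{lem:twin}(iii), it projects onto each $C_i$. We use two known facts.

\begin{itemize}
\item[(C1)] \emph{Compact subsets of $C_i$ have topological dimension at most $r_i$.} Indeed $r_i$ is the maximal dimension of a flat in $X_i$ \cite{CH}. For a proper cocompact CAT(0) space, this number bounds the dimension of compact sets in all asymptotic cones \cite[Theorems~A and~C]{Kle}.
\item[(C2)] \emph{If $W_i$ is not affine, then $C_i$ has a cut point.} Indeed a Weyl-transitive group on $X_i$ contains an isometry with a contracting axis \cite[\S5]{CF}, and such an axis yields cut points in all asymptotic cones \cite[Proposition~3.24]{DMS}.
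\end{itemize}

Fix a subgroup $\ZZ^{r_i}<W_i$. By the flat torus theorem, it acts cocompactly by translations on an $r_i$-flat $\Phi_i\subset\Sigma_i$, which we make into a vector space by choosing an origin. A \textbf{root} is a closed half-space of $\Sigma_i$ bounded by a wall. Roots and their complements are convex (see \cite{CH,Nos}). So if a wall strictly separates two points of $\Phi_i$, its two roots meet $\Phi_i$ in affine half-spaces $\{\xi\geqslant\theta\}$ and $\{-\xi\geqslant\theta'\}$, for some linear form $\xi$. These forms span the dual of $\Phi_i$, because any two sufficiently distant points are strictly separated by a wall. We choose a basis $\xi_1,\dots,\xi_{r_i}$ among them, and call the vectors of the dual basis the \textbf{axes} of $\Phi_i$.

If $W_i$ is affine, then $\Phi_i=\Sigma_i$ and we make a specific choice. The walls of an alcove give forms $\xi_0,\xi_1,\dots,\xi_{r_i}$ with
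\begin{equation}\label{eq:affine}
\xi_0=-\textstyle\sum_{k\geqslant1}\mu_k\xi_k,\qquad\mu_k>0,
\end{equation}
and we keep $\xi_0$ in addition to the basis $\xi_1,\dots,\xi_{r_i}$. In all cases, a \textbf{singular half-space} of $\Phi_i$ is a set $\{\xi\geqslant\theta\}$, where $\xi$ is one of the forms $\pm\xi_k$ and $\theta\in\RR$.

If a root $\alpha$ meets $\Phi_i$ in $\{\xi\geqslant\theta\}$, the convex function $d_0(\cdot,\alpha)$ is bounded, hence constant, on each level set of $\xi$. It therefore grows at least linearly in $\theta-\xi$. Translating by $\ZZ^{r_i}$, we find $c\geqslant1$ such that, for each $\xi=\pm\xi_k$ and for a $c$-dense set of $\theta\in\RR$, there is a root $\alpha$ with
\begin{equation}\label{eq:root}
\alpha\cap\Phi_i=\{\xi\geqslant\theta\}\qquad\text{and}\qquad d_0(u,\alpha)\geqslant\frac{\theta-\xi(u)}c-c\quad\text{for all }u\in\Phi_i .
\end{equation}

A \textbf{chart} is a map $W_i\to X_i$ preserving Weyl distances; it extends to an isometric embedding of $\Sigma_i$. Any map from a subset of $W_i$ to $X_i$ which preserves Weyl distances extends to a chart \cite[Theorem~5.73]{AB}.

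\begin{lem}\label{lem:branch}
Let $\sigma$ be a chart.
\begin{enumerate}
\item For each root $\alpha$ there is a chart $\sigma'$ which agrees with $\sigma$ on $\alpha$ and satisfies $d_0(\sigma'(u),\sigma(\Sigma_i))\geqslant d_0(u,\alpha)$ for all $u\in\Sigma_i$.
\item There is a chart $\sigma'$ with $\sigma'(1)=\sigma(1)$ and $d_0(\sigma'(u),\sigma(\Sigma_i))\geqslant d_0(u,1)/c'-c'$ for all $u\in\Sigma_i$, where $c'$ depends only on $W_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w\in\alpha$ and $ws\notin\alpha$ be adjacent chambers, and let $\tau=wsw^{-1}$. Let $\sigma'$ be any chart with $\sigma'(w)=\sigma(w)$ and $\sigma'(ws)\neq\sigma(ws)$. For $u\notin\alpha$, the retractions onto $\sigma(\Sigma_i)$ centred at $\sigma(w)$ and $\sigma(ws)$ send $\sigma'(u)$ to $\sigma(u)$ and $\sigma(\tau u)$ respectively. They are $1$-Lipschitz, so for every $v\in\Sigma_i$ we have
$$d_0(\sigma'(u),\sigma(v))\geqslant\max\{d_0(u,v),d_0(\tau u,v)\}\geqslant d_0(u,\alpha).$$
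For (i), extend $\sigma|_\alpha$ by sending $ws$ to a third chamber of the panel, and then extend to a chart. For (ii), start with $\sigma'(1)=\sigma(1)$ and, for each generator $s$, a third chamber $\sigma'(s)$ of the $s$-panel of $\sigma(1)$. We obtain the lower bound $\max_sd_0(u,\alpha_s)$, where the $\alpha_s$ are the simple roots. This convex function has compact zero set, so it grows at least linearly.
\end{proof}

A \textbf{frame} at a point $a\in C_i$ consists of:
\begin{itemize}
\item two isometric embeddings $E^1,E^2\colon\Phi_i\to C_i$ which send $0$ to $a$ and whose images meet only in $a$;
\item for each $\eps\in\{1,2\}$ and each singular half-space $H$, an $r_i$-flat $E^{\eps,H}\subset C_i$ which meets $E^\eps(\Phi_i)$ exactly in $E^\eps(H)$.
\end{itemize}
We also regard a frame as a subset of $C_i$, namely the union of these flats.

\begin{lem}\label{lem:frames}
Consider finitely many sequences in $\OO$, each defining a point of $Z$. To each of them, with limit $z$, one can attach frames at $z_1,\dots,z_m$ whose product is contained in $Z$. This can be done so that two sequences whose $i$-th coordinates agree $\omega$-almost everywhere receive the same $i$-th frame.
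\end{lem}

\begin{proof}
For each $x\in X_i$, choose a chart $\sigma^1_x$ with $\sigma^1_x(1)=x$, and let $\sigma^2_x$ be given by Lemma~\ref{lem:branch}(ii). For each root $\alpha$, let $\sigma_x^{\eps,\alpha}$ be obtained from $\sigma^\eps_x$ by Lemma~\ref{lem:branch}(i).

Let $n$ and $\nu$ be positive integers. For each $\xi=\pm\xi_k$ and each integer $b$ with $|b|\leqslant\nu^2$, select a root satisfying \eqref{eq:root} with $|\theta-b\lambda_n/\nu|\leqslant c$. Let $U_\nu$ be a finite $1/\nu$-net in the ball of radius $\nu$ in $\Phi_i$. Let $T_x$ consist of one chamber nearest to each point $\sigma(\lambda_nu)$, where $u\in U_\nu$ and $\sigma$ is one of the charts $\sigma_x^\eps$, or $\sigma_x^{\eps,\alpha}$ with $\alpha$ selected. The size of $T_x$ and the number of given sequences are bounded by some $N_\nu$ independent of $n$.

Now let $\nu=\nu_n$ tend to infinity so slowly that $t(N_{\nu_n})=o(\lambda_n)$. For each $n$, apply Lemma~\ref{lem:generic} to the set $Q$ of $n$-th terms of the given sequences, obtaining automorphisms $k_{n,x}$. If $(x_n)$ is the $i$-th coordinate of one of the sequences, set
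$$E^\eps(u)=\lim_\omega k_{n,x_n}\sigma^\eps_{x_n}(\lambda_nu).$$
Given $H=\{\xi\geqslant\theta\}$, choose selected roots $\alpha_n$ for the form $\xi$ whose parameters satisfy $\theta_n/\lambda_n\to\theta$. Define $E^{\eps,H}$ in the same way, using the charts $\sigma_{x_n}^{\eps,\alpha_n}$. By Lemma~\ref{lem:branch} and \eqref{eq:root}, these flats form a frame. Each of its points is a limit of chambers of $k_{n,x_n}T_{x_n}$. Hence each point of the product of the $m$ frames is a limit of chambers of height $o(\lambda_n)$.
\end{proof}

\begin{lem}\label{lem:tame}
\leavevmode
\begin{enumerate}
\item Two bi-Lipschitz homeomorphisms from a cone of $X_i$ onto a cone of $X_j$ which are at bounded distance from each other are equal.
\item For each $L$ there is $D$ such that any $L$-quasi-isometry of $X_i$ at bounded distance from the identity is within distance $D$ of it.
\end{enumerate}
\end{lem}

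\begin{proof}
(i) Every point of the source is the intersection of two $r_i$-flats, by Lemma~\ref{lem:frames}, and $r_i=r_j$ by (C1). By Lemma~\ref{lem:support}(iii), such a flat has the same image under both maps.

(ii) Otherwise there are such maps whose maximal displacements $\lambda_n$ are finite and tend to infinity. Rescale by $\lambda_n$ around points of maximal displacement. The limit is a non-trivial bi-Lipschitz homeomorphism at bounded distance from the identity, contradicting (i).
\end{proof}

\subsection{Homeomorphisms between asymptotic cones}
Let $Z\subset\prod C_i$ and $Z'\subset\prod C'_j$ be two cones of $\OO$, and let $F=(F_1,\dots,F_m)\colon Z\to Z'$ be a bi-Lipschitz homeomorphism. We say that $i$ \textbf{controls} $j$ at $z\in Z$ if $F_j(z')=F_j(z)$ for all $z'\in Z$ with $z'_i=z_i$.

\begin{prop}\label{prop:cone}
For each $z\in Z$ there is a permutation $\pi$ such that $i$ controls $\pi(i)$ at $z$ for all $i$.
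\end{prop}

\begin{proof}
Fix a sequence in $\OO$ representing $z$. A \emph{configuration} is a finite family of sequences containing this one, together with frames given by Lemma~\ref{lem:frames}. We refer to its members by their limit points. By Lemma~\ref{lem:twin}(iii), any $z'\in Z$ with $z'_i=z_i$ has a representative which shares its $i$-th frame with $z$.

Let $\zeta$ be a member of a configuration, and consider a product $E=\prod_iE_i^{\eps_i}$ of flats from its frames. Replacing one factor by $E_i^{\eps_i,H}$, we see that every coordinate half-space of $E$ is its intersection with another $r$-flat of $Z$. Hence every compact segment of $E$ parallel to an axis is an intersection of finitely many $r$-flats of $Z$, and Proposition~\ref{prop:app} applies to $F\circ E$. So each axis has a \emph{target} $j$, meaning that $F_j$ is the only component which varies along the lines parallel to it. Moreover exactly $r_j$ axes have target $j$.

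The target is the index of the only unbounded component of $F$ on the line through $\zeta$ in the given direction. Therefore the target of an axis of $E_i^{\eps}$ does not depend on the other factors of $E$, and it is the same at two members sharing their $i$-th frame. Let $a_{ij}(\zeta)$ be the number of axes of $E_i^\eps$ with target $j$. Since $\sum_ia_{ij}=r_j$, each row of this matrix is determined by the others. Thus the matrix does not depend on the $\eps_i$, and it is the same at two members sharing all frames but one.

\medskip\noindent
\emph{Step 1. If $W_i$ is affine, then row $i$ has a single non-zero entry.}
Let $e_1,\dots,e_{r_i}$ be the axes of $\Phi_i$. Proposition~\ref{prop:app} also applies when $\xi_1$ is replaced by $\xi_0$. By \eqref{eq:affine}, the vector $\mu_1e_k-\mu_ke_1$ is parallel to an axis of this new system for each $k\geqslant2$. Only one component of $F$ varies along it, so $e_1$ and $e_k$ have the same target.

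\medskip\noindent
\emph{Step 2. If $a_{ij}(z)=r_j$ and $z'$ shares its $i$-th frame with $z$, then $F_j(z')=F_j(z)$.}
Let $P^\eps\subset E_i^\eps(\Phi_i)$ be the $r_j$-flat through $z_i$ spanned by the axes with target $j$. For $\zeta\in\{z,z'\}$ and $b\in P^1\cup P^2$, let $g_\zeta(b)$ be the value of $F_j$ at the point obtained from $\zeta$ by replacing its $i$-th coordinate by $b$. The other components of $F$ do not depend on $b$, so $g_\zeta$ is a bi-Lipschitz embedding. The maps $g_z$ and $g_{z'}$ are at bounded distance, hence $g_z(P^\eps)=g_{z'}(P^\eps)$ by Lemma~\ref{lem:support}(iii). Since $P^1\cap P^2=\{z_i\}$, we obtain $g_z(z_i)=g_{z'}(z_i)$.

\medskip\noindent
\emph{Step 3. If $W_j$ is not affine, then some $i$ controls $j$ at $z$.}
Suppose not. For each $i$, choose $z^i\in Z$ sharing its $i$-th frame with $z$ and such that $F_j(z^i)\neq F_j(z)$. Let $b$ be a cut point of $C'_j$. As $F_j$ is onto, there are two points of $Z$ whose images lie in different components of $C'_j\setminus\{b\}$. By Lemma~\ref{lem:twin}(iv), they can be joined to $z$ by chains in which consecutive members share all frames but at most one. Form a configuration containing the $z^i$ and these chains.

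By Step 2, column $j$ has at least two non-zero entries at $z$, hence at all members of the chains. In particular $r_j\geqslant2$. For such a member $\zeta$, the set $R_\zeta=F_j\big(\prod_iE^1_i(\Phi_i)\big)$ is a bi-Lipschitz $r_j$-flat containing $F_j(\zeta)$. So $R_\zeta\setminus\{b\}$ lies in one component of $C'_j\setminus\{b\}$. Two consecutive members $\zeta,\zeta'$ share their $i$-th frame for some $i$ with $a_{ij}\neq0$. Hence $R_\zeta$ and $R_{\zeta'}$ contain bi-Lipschitz lines at bounded distance from each other. Far from $b$, these lines are joined by geodesics avoiding $b$. All the sets $R_\zeta\setminus\{b\}$ therefore lie in the same component, contrary to the choice of the chains.

\medskip\noindent
\emph{Step 4. Conclusion.}
Suppose that $W_i$ is not affine. Step 3, applied to $F^{-1}$ at $F(z)$, gives $j$ such that $F_j(z')=F_j(z)$ implies $z'_i=z_i$. Then every axis of the $i$-th frame at $z$ has target $j$. Together with Step 1, this shows that in any configuration each row of $(a_{ij}(z))$ has a single non-zero entry. No column is zero, so there is a permutation $\pi$ with $a_{i\pi(i)}(z)=r_{\pi(i)}$ for all $i$.

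Finally, for each pair $(i,j)$ such that $i$ does not control $j$ at $z$, choose a point witnessing this, represented so as to share its $i$-th frame with $z$. Take a configuration containing all these points. By Step 2, its permutation $\pi$ has the required property.
\end{proof}

The permutation is unique, for it satisfies:
\begin{equation}\label{eq:test}
\text{if $z'$ and $z$ differ only in coordinate $i$, then $F(z')$ and $F(z)$ differ only in coordinate $\pi(i)$.}
\end{equation}
By Lemma~\ref{lem:frames} there are such points $z'\neq z$ arbitrarily close to $z$. So $\pi$ is even the only permutation for which the control condition holds in a neighbourhood of $z$.

\subsection{Proof of the splitting theorem}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Fix $L$. For an $L$-quasi-isometry $f$ of $\OO$, a point $p\in\OO$, a radius $R$ and a permutation $\pi$, set
$$\Delta(f,p,R,\pi)=\max\big\{d(f(p)_{\pi(i)},f(q)_{\pi(i)}) : 1\leqslant i\leqslant m,\ q\in\OO\cap B(p,R),\ q_i=p_i\big\}.$$
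Let $\pi(f,p,R)$ be a permutation minimizing this quantity.

Take any sequences $f_n$, $p_n$ and $R_n\to\infty$. The limit $F$ of the $f_n$ is a bi-Lipschitz homeomorphism between the cones of scale $R_n$ based at $p_n$ and at $f_n(p_n)$. Let $\pi$ be its permutation at the base point. Then $\lim_\omega\Delta(f_n,p_n,R_n,\pi)/R_n=0$, and so the same holds for the minimizers. By Lemma~\ref{lem:twin}(iii), the permutation $\lim_\omega\pi(f_n,p_n,R_n)$ then satisfies the control condition near the base point. Hence it equals $\pi$.

Changing $p_n$ and $R_n$ by bounded amounts does not change $F$. It follows that there is $R_0$, depending only on $L$, such that $\pi(f,p,R)=\pi(f,p',R')$ whenever $R,R'\geqslant R_0$, $|R-R'|\leqslant1$ and $d(p,p')\leqslant2$. Thus, for $R\geqslant R_0$, the permutation $\pi_f=\pi(f,p,R)$ depends only on $f$. Moreover the non-decreasing function
$$\Theta(R)=\sup_{f,\,p}\Delta(f,p,R,\pi_f)$$
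satisfies $\Theta(R)=o(R)$.

Consequently, any limit $F$ of $L$-quasi-isometries with permutation $\pi$ has the form $F(z)_{\pi(i)}=\bar F_i(z_i)$. By Lemma~\ref{lem:twin}(iii), the map $\bar F_i$ is defined on all of $C_i$ and is Lipschitz. The same applies to $F^{-1}$, which is a limit of quasi-inverses and has permutation $\pi^{-1}$ by \eqref{eq:test}. So $\bar F_i\colon C_i\to C'_{\pi(i)}$ is a bi-Lipschitz homeomorphism.

We claim that $\Theta$ is bounded. Suppose not. Since $\Theta(R)=o(R)$, there are $R_n\to\infty$ with $\Theta(2R_n)\leqslant2\Theta(R_n)$. Set $\lambda_n=\Theta(R_n)$. After extraction, we find $i$ and $\pi$, maps $f_n$ with permutation $\pi$, and points $p_n,p'_n\in\OO$ with the same $i$-th coordinate, such that
$$d(p_n,p'_n)\leqslant R_n\qquad\text{and}\qquad d\big(f_n(p_n)_{\pi(i)},f_n(p'_n)_{\pi(i)}\big)=\lambda_n .$$
Take the limit of the $f_n$ at scale $\lambda_n$, once based at $p_n$ and once based at $p'_n$. This gives two bi-Lipschitz homeomorphisms $\bar F_i$ and $\bar F'_i$ between the same cones $C_i$ and $C'_{\pi(i)}$, and they differ at the base point.

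Let $a\in C_i$ be represented by $(x_n)$. Lemma~\ref{lem:twin}(iii) gives points $q_n,q'_n\in\OO$ with $i$-th coordinate $x_n$, at distance $O(\lambda_n)=o(R_n)$ from $p_n$ and $p'_n$ respectively. For $\omega$-almost all $n$ we have $d(q_n,q'_n)\leqslant2R_n$. So the coordinates of index $\pi(i)$ of $f_n(q_n)$ and $f_n(q'_n)$ are at distance at most $\Theta(2R_n)\leqslant2\lambda_n$. Thus $\bar F_i$ and $\bar F'_i$ are at bounded distance. This contradicts Lemma~\ref{lem:tame}(i) and proves the claim.

For $x\in X_i$, choose $p\in\OO$ with $p_i=x$ and set $\varphi_i(x)=f(p)_{\pi_f(i)}$. Another choice of $p$ changes this by at most $\sup\Theta$. By Lemma~\ref{lem:twin}(iii), the map $\varphi_i$ is coarsely Lipschitz. The same construction, applied to a quasi-inverse of $f$, gives a quasi-inverse of $\varphi_i$. All constants depend only on $L$.
\end{proof}

\section{Rigidity of twin building lattices}\label{sec:rigid}

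We now show that a quasi-isometry with given constants is determined, up to bounded distance, by its restriction to a ball of fixed radius. Theorem~\ref{thm:main} will follow formally.

\subsection{Propagation through the twinning}
Let $\QQ(L)$ be the set of maps $\psi=\psi_1\times\dots\times\psi_m$ of $X$ such that each $\psi_i$ is an $L$-quasi-isometry of $X_i$ and $h\circ\psi\leqslant L$ on $\OO$. We also write $\psi=\psi_+\times\psi_-$. The set $\QQ(L)$ is invariant under conjugation by $\Gamma$. By local finiteness, any sequence in $\QQ(L)$ which moves some chamber a bounded amount has a subsequence converging pointwise to an element of $\QQ(L)$.

\begin{lem}\label{lem:half}
For each $L$ there is $D$ with the following property. If $\psi\in\QQ(L)$ and one of $\psi_+,\psi_-$ is at bounded distance from the identity, then $\psi$ is within distance $D$ of the identity.
\end{lem}

\begin{proof}
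Suppose that $\psi_+$ is within distance $c$ of the identity. Given $y\in X_-$, Lemma~\ref{lem:twin}(ii) provides $x$ opposite $y$ such that
$$d(y,\psi_-y)=h(x,\psi_-y)\leqslant h(\psi_+x,\psi_-y)+c\leqslant L+c .$$
So every $\psi_i$ is at bounded distance from the identity, and Lemma~\ref{lem:tame}(ii) applies.
\end{proof}

\begin{prop}\label{prop:local}
For all $L$ and $c$ there is $R$ with the following property. If $\psi\in\QQ(L)$ is within distance $c$ of the identity on $B(o,R)$, then it is at bounded distance from the identity on $X$.
\end{prop}

\begin{proof}
Let $D$ be given by Lemma~\ref{lem:half}. Given $\psi\in\QQ(L)$, call a chamber of $X_\pm$ \emph{stable} if $\psi_\pm$ moves it by at most $D$, and call a set stable if all its chambers are. We claim that for each $t\geqslant1$ there is $\rho(t)\geqslant t$, independent of $\psi$, such that the following holds, also with signs exchanged:

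\medskip
\noindent$(*)$\quad\emph{if $h(x,y)\leqslant t$, and if $B(x,\rho(t))$ and $y$ are stable, then $B(y,t)$ is stable.}
\medskip

\noindent
Otherwise there are counterexamples $\psi^n,x_n,y_n$ with $n$ in place of $\rho(t)$. The group $\Gamma$ has finitely many orbits on $\{h\leqslant t\}$. After conjugating and extracting, we may therefore assume that $(x_n,y_n)=(x,y)$ is constant and that $\psi^n$ converges pointwise to some $\psi\in\QQ(L)$. Then $X_+$ is stable for $\psi$, hence so is $X_-$ by Lemma~\ref{lem:half}. But $\psi^n_-=\psi_-$ on $B(y,t)$ for large $n$. This contradiction proves $(*)$.

Set $t=\rho(1)$, and suppose first that $o_+$ and $B(o_-,\rho(t))$ are stable. Let $y\in X_-$ be arbitrary. By Lemma~\ref{lem:twin}(i), there is a gallery $o_+=x_0,x_1,\dots,x_k$ of chambers opposite $o_-$ such that $x_k$ is opposite $y$. Applying $(*)$, with signs exchanged, to the pairs $(x_l,o_-)$ in turn, we find that all the balls $B(x_l,t)$ are stable. In particular $B(x_k,\rho(1))$ is stable. Applying $(*)$ to $(x_k,y)$, we conclude that if $y$ is stable then so are its neighbours. Since $X_-$ is connected, it is stable, and Lemma~\ref{lem:half} shows that $\psi$ is at bounded distance from the identity.

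Now suppose that the proposition fails, with counterexamples $\psi^n$ for $R=n$. A subsequence converges pointwise to a map within distance $c$ of the identity, hence within distance $D$ of it. So $o_+$ and $B(o_-,\rho(t))$ are stable for some $\psi^n$, contradicting the previous paragraph.
\end{proof}

\subsection{Finiteness}

\begin{prop}\label{prop:finite}
Let $L\geqslant1$.
\begin{enumerate}
\item There is $D$ such that any $L$-quasi-isometry of $\Gamma$ at bounded distance from the identity is within distance $D$ of it.
\item The $L$-quasi-isometries of $\Gamma$ fixing $1$ represent only finitely many elements of $\QI(\Gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}
By non-distortion, we may replace $(\Gamma,1)$ by $(\OO,o)$.

(i) Such a map induces the identity on cones, so its permutation is trivial. As $\OO$ projects onto each $X_i$, the maps $\varphi_i$ of Theorem~\ref{thm:split} are at bounded distance from the identity. Apply Lemma~\ref{lem:tame}(ii).

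(ii) Suppose that the $L$-quasi-isometries $f_1,f_2,\dots$ fix $o$ and represent distinct classes. Let $\varphi^n\colon X\to X$ be the product maps given by Theorem~\ref{thm:split}. They move $o$ by a bounded amount. After extraction, they have the same permutation and converge pointwise. Let $\bar\varphi^n$ be a quasi-inverse of $\varphi^n$, chosen factor by factor with uniform constants, and set $\psi^n=\bar\varphi^{n+1}\circ\varphi^n$.

The sets $\varphi^n(\OO)$ are at uniformly bounded Hausdorff distance from $\OO$, so the $\psi^n$ belong to a single set $\QQ(L'')$. Moreover $\psi^n$ is uniformly close to the identity wherever $\varphi^n=\varphi^{n+1}$, hence on any given ball once $n$ is large. By Proposition~\ref{prop:local}, the maps $f_n$ and $f_{n+1}$ are at bounded distance for large $n$, a contradiction.
\end{proof}

\subsection{Proof of rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
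Left multiplication defines a homomorphism $\Gamma\to\QI(\Gamma)$, whose kernel is finite by Proposition~\ref{prop:finite}(i). On a thick irreducible building, a normal subgroup of a strongly transitive group acts trivially or chamber-transitively \cite[\S6.2.7]{AB}. Each $X_i$ is infinite, so the kernel is trivial. We view $\Gamma$ as a subgroup of $\QI(\Gamma)$. Proposition~\ref{prop:finite}(ii) then says:

\medskip
\noindent$(**)$\quad\emph{for each $L$, the classes of $L$-quasi-isometries lie in finitely many cosets $\Gamma g$ of $\QI(\Gamma)$.}
\medskip

(i) Let $f$ be an $L$-quasi-isometry of $\Gamma$. So is $f\circ\gamma$ for every $\gamma\in\Gamma$. By $(**)$, the double coset $\Gamma[f]\Gamma$ is a finite union of cosets $\Gamma g$. This means that $\Gamma_1=\Gamma\cap[f]^{-1}\Gamma[f]$ has finite index in $\Gamma$. Likewise $\Gamma_2=[f]\Gamma[f]^{-1}\cap\Gamma$ has finite index, and conjugation by $[f]$ is an isomorphism $a\colon\Gamma_1\to\Gamma_2$.

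For $\gamma\in\Gamma_1$, the $L$-quasi-isometries $f\circ\gamma$ and $a(\gamma)\circ f$ are at bounded distance. By Proposition~\ref{prop:finite}(i), the bound does not depend on $\gamma$. Evaluating at $1$ shows that $f(\gamma)$ is uniformly close to $a(\gamma)f(1)$, hence to $a(\gamma)$. So $\Comm(\Gamma)\to\QI(\Gamma)$ is onto. It is injective because any commensuration $a$ satisfies $[a]\gamma[a]^{-1}=a(\gamma)$ on its domain.

(ii) Let $f\colon\Lambda\to\Gamma$ be a quasi-isometry with quasi-inverse $\bar f$. The maps $f_\lambda=f\circ\lambda\circ\bar f$, for $\lambda\in\Lambda$, are quasi-isometries of $\Gamma$ with uniform constants, and $\beta(\lambda)=[f_\lambda]$ defines a homomorphism $\Lambda\to\QI(\Gamma)$. By $(**)$, the subgroup $\Lambda_0=\beta^{-1}(\Gamma)$ has finite index. For $\lambda\in\Lambda_0$, Proposition~\ref{prop:finite}(i) shows that $f_\lambda$ is uniformly close to left multiplication by $\beta(\lambda)$. Evaluating at $f(1)$, we see that $\beta$ is at bounded distance from $f$ on $\Lambda_0$. Being a quasi-isometry, $\beta\colon\Lambda_0\to\Gamma$ has finite kernel and image of finite index.

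Finally, the elements of this kernel have finite conjugacy classes in $\Lambda$, so they are trivial in $\QI(\Lambda)$. If $\Lambda$ is itself a twin building lattice, the kernel is therefore trivial. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
An infinite simple group has no proper subgroup of finite index and no non-trivial finite normal subgroup. Hence $\Comm(\Gamma)=\Aut(\Gamma)$ and, if $\Lambda$ is simple too, the homomorphism of Theorem~\ref{thm:main}(ii) is an isomorphism from $\Lambda$ onto $\Gamma$.
\end{proof}

\appendix
\section{Top-dimensional flats in products}\label{sec:app}

Here we work with arbitrary complete CAT(0) spaces. We write $\dim Y\leqslant r$ if all compact subsets of $Y$ have topological dimension at most $r$; these bounds add up in products. A \textbf{bi-Lipschitz $r$-flat} is the image of a bi-Lipschitz embedding of $\RR^r$, where $r\geqslant1$. Our goal is the following criterion.

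\begin{prop}\label{prop:app}
Let $Y=Y_1\times\dots\times Y_m$ be a product of complete CAT(0) spaces with $\dim Y_j\leqslant r_j$, and let $r=\sum_jr_j$. Let $e\colon\RR^r\to Y$ be a bi-Lipschitz embedding. Assume that the image of each compact segment parallel to a coordinate axis is an intersection of finitely many bi-Lipschitz $r$-flats. Then the coordinates of $\RR^r$ can be partitioned into sets $I_1,\dots,I_m$ with $|I_j|=r_j$, so that the $j$-th component of $e$ depends only on the coordinates in $I_j$.
\end{prop}

\subsection{Local homology}
Homology is singular homology with coefficients in $\FF_2$. The first lemma is standard (compare \cite[\S6]{KL} and \cite{Kle}); we include a proof for these coefficients.

\begin{lem}\label{lem:support}
Let $Y$ be a complete CAT(0) space with $\dim Y\leqslant r$.
\begin{enumerate}
\item We have $H_k(Y,U)=0$ for all open $U\subset Y$ and all $k>r$.
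\item Let $B$ be the image of a closed Euclidean ball in a bi-Lipschitz $r$-flat $E$, and let $p\in Y\setminus\partial B$. The fundamental class of $B$ is non-zero in $H_r(Y,Y\setminus\{p\})$ if and only if $p\in B$.
\item Two bi-Lipschitz embeddings $e,e'\colon\RR^r\to Y$ at bounded distance have the same image.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Any class is carried by a compact pair $(A,A')$ with $A'\subset U$. Map $A$ to the nerve, of dimension at most $r$, of a fine open cover, and map the nerve back to $Y$ by geodesic coning. The composite is uniformly close to the inclusion, hence homotopic to it as a map $(A,A')\to(Y,U)$. It factors through a simplicial pair of dimension at most $r$.

(ii) The class is clearly zero if $p\notin B$. Suppose that it is zero and $p\in B$. Then there is a chain $c$, with compact support $A$ not containing $p$, such that $B+c$ is a cycle. Choose $\eta>0$ such that the ball $B(p,2\eta)$ misses $A\cup\partial B$. Let $B'\subset B\cap B(p,\eta)$ be the image of an open Euclidean ball around $p$.

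By the Tietze theorem there is a continuous retraction $\rho\colon Y\to E$. If $U$ is a small enough open neighbourhood of $A\cup B$, then $\rho$ moves the points of $U\cap B(p,2\eta)$ by less than $\eta$. Define a map from $U$ to the $r$-sphere $E/(E\setminus B')$ by using $\rho$ on $B(p,2\eta)$ and the base point elsewhere. It is continuous and sends $B+c$ to the fundamental class. But $H_r(U)=0$, because $H_{r+1}(Y,U)=0$ and $Y$ is contractible. This is a contradiction.

(iii) Let $p=e(u)$ and let $B_0\subset\RR^r$ be a large ball centred at $u$. The geodesic homotopy from $e$ to $e'$ avoids $p$ on $\partial B_0$. So $e(B_0)$ and $e'(B_0)$ have the same class at $p$, and (ii) gives $p\in e'(B_0)$. The other inclusion is symmetric.
\end{proof}

A \textbf{rectangle} in $Y_1\times Y_2$ is a product of two closed sets.

\begin{lem}\label{lem:rect}
Let $Y=Y_1\times Y_2$ with $\dim Y_j\leqslant r_j$, and let $E\subset Y$ be a bi-Lipschitz $r$-flat, where $r=r_1+r_2$. Then each point of $E$ has a neighbourhood $N$ in $Y$ such that $E\cap N$ is a finite union of rectangles.
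\end{lem}

\begin{proof}
Let $B\subset E$ be a ball around the point, as in Lemma~\ref{lem:support}(ii). Let $N=N_1\times N_2$ be a closed neighbourhood of the point with $E\cap N\subset B\setminus\partial B$. By the K\"unneth formula and Lemma~\ref{lem:support}(i),
$$H_r(Y,Y\setminus N)=H_{r_1}(Y_1,Y_1\setminus N_1)\otimes H_{r_2}(Y_2,Y_2\setminus N_2).$$
The same formula holds, naturally, with a point in place of $N$. The class $[B]$ lies in $V_1\otimes V_2$ for some finite subspaces $V_j$ of the two factors.

For $a\in N_j$, let $K_j(a)$ be the kernel of $V_j\to H_{r_j}(Y_j,Y_j\setminus\{a\})$. By Lemma~\ref{lem:support}(ii), a point $(a_1,a_2)\in N$ belongs to $E$ if and only if $[B]$ is non-zero in $V_1/K_1(a_1)\otimes V_2/K_2(a_2)$. Chains have compact support, so a class which vanishes at $a$ also vanishes at nearby points. Hence, for each subspace $K\subset V_j$, the set $A_j(K)=\{a\in N_j:K_j(a)\subset K\}$ is closed. Now $E\cap N$ is the union of the rectangles $A_1(K)\times A_2(K')$ over the finitely many pairs $(K,K')$ such that $[B]$ is non-zero in $V_1/K\otimes V_2/K'$.
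\end{proof}

\subsection{Staircases}
An arc in $Y_1\times Y_2$ has \textbf{type $1$} if its second coordinate is constant, and \textbf{type $2$} if its first coordinate is constant. It is a \textbf{staircase} if it is a finite concatenation of arcs of these two types.

\begin{lem}\label{lem:stair}
A compact arc $J\subset Y_1\times Y_2$ which is a finite union of rectangles is a staircase.
\end{lem}

\begin{proof}
Every subarc of $J$ contains a subarc $J'$ lying in one of the rectangles, say $A_1\times A_2$. If the projection $P$ of $J'$ to $Y_1$ is not a point, then the sets $P\times\{b\}$ with $b\in A_2$ are disjoint subarcs of $J$ of the same positive diameter, so $A_2$ is finite. Otherwise the symmetric argument shows that $A_1$ is finite. Thus the rectangles having a finite side cover a dense closed subset of $J$, that is, all of $J$.

It follows that $J\subset(M_1\times Y_2)\cup(Y_1\times M_2)$ for some finite sets $M_1,M_2$. Each of the finitely many components of $J\setminus(M_1\times M_2)$ then lies in a single set $\{a\}\times Y_2$ or $Y_1\times\{b\}$.
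\end{proof}

Given an embedding into $Y_1\times Y_2$, the type of a segment of the source means the type of its image.

\begin{lem}\label{lem:grid}
Let $I,I'$ be compact intervals and let $e=(u,v)\colon I\times I'\to Y_1\times Y_2$ be a continuous injection which maps every segment parallel to a side onto a staircase. If one segment $I\times\{t_0\}$ has type $1$, then so do all segments $I\times\{t\}$. The same holds for type $2$.
\end{lem}

\begin{proof}
Suppose not. Shrinking $I$, we may assume that some $I\times\{t_1\}$ has type $2$, say with $t_1>t_0$. Let $N(s)$ be the least number of pieces of type $1$ or $2$ into which $\{s\}\times[t_0,t_1]$ can be cut. A limit of such subdivisions is again one, possibly with degenerate pieces, so the sets $\{N\leqslant k\}$ are closed. By Baire's theorem, we may shrink $I$ so that $N$ is a constant $k$. The minimal subdivision is unique, since its types alternate. The same limit argument then shows that its points
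$$t_0=\tau_0(s)<\tau_1(s)<\dots<\tau_k(s)=t_1$$
depend continuously on $s$, and that the type of its $l$-th piece does not depend on $s$.

We prove by induction on $l$ that $v$ is constant on the graph of $\tau_l$. For $l=k$ this contradicts the injectivity of $e$. The case $l=0$ is our hypothesis, and the step from $l-1$ to $l$ is clear if the $l$-th pieces have type $1$.

Suppose that they have type $2$. On the strip $\tau_{l-1}(s)\leqslant t\leqslant\tau_l(s)$, we then have $u(s,t)=u(s,\tau_{l-1}(s))$. This is an injective function of $s$, by the induction hypothesis. So every segment of the strip which is parallel to $I$ has type $1$. It remains to show that $\tau=\tau_l$ is constant.

If it is not, then $l<k$ and the $(l+1)$-th pieces have type $1$. Take an interval on which $\tau$ is not constant, so short that $\tau_{l-1}(s)<\tau(s')<\tau_{l+1}(s)$ for all its points $s,s'$. In it, let $s_0$ be a minimum point of $\tau$, and let $s_1$ be a maximum point nearest to $s_0$. Move $s_0$ towards $s_1$, without reaching it, until the segment from $(s_0,\tau(s_1))$ to $(s_1,\tau(s_1))$ has a single type. Then replace $s_0$ by a minimum point of $\tau$ between $s_0$ and $s_1$. We still have $\tau(s_0)<\tau(s_1)$. Consider the four points
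$$A=(s_0,\tau(s_0)),\quad B=(s_1,\tau(s_0)),\quad C=(s_1,\tau(s_1)),\quad D=(s_0,\tau(s_1)).$$
The side $AB$ lies in the strip and $AD$ lies in an $(l+1)$-th piece. Both have type $1$, so $v(B)=v(D)$. The side $BC$ lies in an $l$-th piece, so $u(B)=u(C)$ and $v(C)\neq v(B)=v(D)$. Hence $DC$ has type $2$, and $u(D)=u(C)=u(B)$. Thus $e(B)=e(D)$, contrary to injectivity.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Proposition~\ref{prop:app}]
Suppose first that $m=2$. By Lemma~\ref{lem:rect} and compactness, the image of a compact segment parallel to an axis is a finite union of rectangles. By Lemma~\ref{lem:stair} it is a staircase. So each axis is a locally finite union of intervals of type $1$ or $2$. By Lemma~\ref{lem:grid}, applied to one coordinate at a time, each of these intervals keeps its type when the other coordinates are changed.

Choose one such interval on each axis, and let $k$ be the number of chosen intervals of type~$1$. The first component of $e$ embeds their product in $Y_1$, so $k\leqslant r_1$. Likewise $r-k\leqslant r_2$. Hence $k=r_1$ for every choice. It follows that all intervals on a given axis have the same type, and that exactly $r_1$ axes have type $1$.

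In general, apply this to $Y_j$ and the product of the other factors. We obtain a set $I_j$ of $r_j$ coordinates, such that the $j$-th component of $e$ depends only on them and no other component depends on them. The sets $I_j$ are disjoint because $e$ is injective, so they form a partition.
\end{proof}

\end{document}
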